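\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Scattering for the energy-critical ZK equation]{On global existence and scattering for the energy-critical Zakharov-Kuznetsov equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This work concerns large solutions of the energy-critical generalized Zakharov-Kuznetsov equation $\partial_tu+\partial_{x_1}(\Delta u\pm u^5)=0$ in $\R^3$. In the defocusing case, we prove that every initial condition in $\dot H^1(\R^3)$ generates a global solution which scatters. In the focusing case, we prove the same result below the ground state, which is the sharp threshold. The data need not have any symmetry, finite mass, or weighted decay. As a consequence, smooth data remain smooth for all time, and we compute the asymptotic energy of the solution on every moving half-space.

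The main step is a rigidity theorem. A half-space energy estimate forces a minimal non-scattering solution to travel to the left, and this motion gives it spatial decay and finite mass. We then exclude it with a transverse Morawetz estimate, whose weight is fitted to the unknown path of the solution by optimal transport.
\end{abstract}
\maketitle

\section{Introduction}

We study the initial value problem (IVP) for the quintic generalized \emph{Zakharov-Kuznetsov} (ZK) equation in three dimensions,
\begin{equation}\label{ZK}
\left\{\begin{aligned}
&\partial_tu+\partial_{x_1}\Delta u+\mu\,\partial_{x_1}(u^5)=0,\qquad x=(x_1,y)\in\R\times\R^2,\ t\in\R,\\
&u(x,0)=u_0(x).
\end{aligned}\right.
\end{equation}
Here $u$ is real valued, and $\mu=-1$ (defocusing) or $\mu=1$ (focusing). The equation with quadratic nonlinearity was introduced in \cite{ZK} as a model for ion-acoustic waves in a magnetized plasma. The flow of \eqref{ZK} conserves the energy
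\[
E(u)=\int_{\R^3}e(u)\dd x,\qquad e(u)=\tfrac12|\nabla u|^2-\tfrac{\mu}{6}u^6.
\]
The scaling $u\mapsto\lambda^{1/2}u(\lambda x,\lambda^3t)$ preserves both the equation and the energy, so the problem is \emph{energy-critical}. In particular, conservation of energy does not by itself extend local solutions to global ones. When $\mu=1$, the \emph{ground state} $W=(1+|x|^2/3)^{-1/2}$ is a stationary solution.

Concerning well-posedness, the dispersive and smoothing estimates for the three-dimensional linear equation were obtained by Linares and Saut \cite{LS} and by Ribaud and Vento \cite{RV}. Gr\"unrock \cite{Gr} proved local well-posedness, and global well-posedness for small data, at the critical regularity for a range of powers that includes \eqref{ZK}. For the quadratic equation, see \cite{HK} for small data scattering in high dimensions, and \cite{Se} for the final state problem in $\R^3$.

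More is known about large data in one dimension. For defocusing generalized Korteweg-de Vries (KdV) equations, scattering was proved by Dodson \cite{Do1} and by Farah, Linares, Pastor and Visciglia \cite{FLPV}; see \cite{CLS,foc} for recent work on related and focusing models. The proofs in \cite{Do1,FLPV} rest on Tao's monotonicity formula \cite{Tao}, which compares the velocities of the centers of mass and energy. For ZK this comparison has no sign even for the linear flow, because the group velocity is not a function of $|\xi|$.

For the energy-critical Schr\"odinger equation in $\R^3$, the defocusing problem was solved by Bourgain \cite{Bo} for radial data, and by Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} in general. The focusing threshold theorem is due to Kenig and Merle \cite{KM} for radial data. The symmetry assumption was removed by Killip and Visan \cite{KV} in dimensions $n\ge5$, and by Dodson \cite{Do2} when $n=4$.

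Our starting point is the one-sided propagation discovered by Kato \cite{Ka} for the KdV equation. Linares and Ponce \cite{LP}, and Mendez and Ria\~no \cite{MR}, used weighted energy estimates to show that the quadratic ZK flow propagates regularity and decay on suitable half-spaces. In those works the decay is assumed initially and is followed for a bounded time. In this paper we use a half-space estimate globally in time, in order to \emph{produce} decay for solutions that do not disperse. This leads to the analogues for \eqref{ZK} of the theorems of \cite{CKSTT} and \cite{KM}, both without symmetry. To our knowledge, no large data global result for \eqref{ZK} has appeared in the literature.

\subsection{Main results}
Let $S(t)=e^{-t\partial_{x_1}\Delta}$ be the linear group. Its symbol is $e^{it\omega(\xi)}$, where $\omega(\xi)=\xi_1|\xi|^2$. For a time interval $I$ we use the following norms on $\R^3\times I$:
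\begin{gather*}
\|u\|_{Z(I)}=\|u\|_{L^{16/3}_{x_1}L^{16}_{y,t}},\qquad
\|u\|_{Y(I)}=\|u\|_{Z(I)}+\|\nabla u\|_{L^4_{x,t}},\\
\|u\|_{X(I)}=\|\nabla u\|_{L^\infty_tL^2_x}+\|u\|_{Y(I)}+\|\nabla^2u\|_{L^\infty_{x_1}L^2_{y,t}}.
\end{gather*}
A \emph{solution} on $I$ is a function $u\in C(I;\dot H^1)$ which has finite $X$ norm on compact subintervals and satisfies Duhamel's formula. We set
\[
\begin{aligned}
&E_*=\infty,&&\A=\dot H^1(\R^3)&&\text{if }\mu=-1,\\
&E_*=E(W),&&\A=\{f\in\dot H^1:E(f)<E_*,\ \|\nabla f\|_2<\|\nabla W\|_2\}&&\text{if }\mu=1.
\end{aligned}
\]

\begin{theorem}\label{main}
Let $\mu=\pm1$ and $u_0\in\A$. Then the IVP \eqref{ZK} has a unique global solution $u$. It satisfies $\|u\|_{X(\R)}\le C(E(u_0))$, where $C$ is a finite nondecreasing function on $[0,E_*)$. Moreover, there exist $u_\pm\in\dot H^1$ such that
\[
\lim_{t\to\pm\infty}\|u(t)-S(t)u_\pm\|_{\dot H^1}=0.
\]
\end{theorem}

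The next result describes the solution on the half-spaces $\mathcal H_{\{\sigma,\kappa\}}=\{x:\sigma\cdot x>\kappa\}$ considered in \cite{MR}.

\begin{cor}\label{cor}
Let $u$ be as in Theorem \ref{main}.
\begin{itemize}
\item[(i)] We have $\|u(t)\|_6\to0$ as $|t|\to\infty$. For all $\sigma\ne0$ and $\kappa,\nu\in\R$,
\[
\lim_{t\to+\infty}\int_{\mathcal H_{\{\sigma,\kappa-\nu t\}}}|\nabla u(x,t)|^2\dd x=\int_{\{\sigma\cdot\nabla\omega(\xi)<\nu\}}|\xi|^2|\widehat{u_+}(\xi)|^2\dd\xi.
\]
When $\nu=0$, the limit vanishes for all $u_0\in\A$ if and only if $\sqrt3\,\sigma_1\ge(\sigma_2^2+\sigma_3^2)^{1/2}$.
\item[(ii)] If $\nabla u_0\in H^m$ for some $m\in\mathbb N$, then $\sup_{t\in\R}\|\nabla u(t)\|_{H^m}<\infty$.
\end{itemize}
\end{cor}

Following the scheme of Kenig and Merle \cite{KM}, we deduce Theorem \ref{main} from a rigidity statement.

\begin{defi}\label{defcompact}
A global solution $u$ is \emph{compact} if there exist a compact set $\K_0\subset\dot H^1\setminus\{0\}$, scales $0<\lambda(t)\le1$ and centers $z(t)=(z_1(t),\bar z(t))\in\R\times\R^2$ such that
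\[
\lambda(t)^{1/2}u\big(\lambda(t)\cdot+z(t),t\big)\in\K_0\qquad\text{for all }t\in\R.
\]
\end{defi}

\begin{theorem}\label{rigid}
There is no compact solution with $u(0)\in\A$.
\end{theorem}

The proof of Theorem \ref{rigid} has two parts. First, the energy flux through the planes $\{x_1=\text{const}\}$ has a sign on all of $\A$. Hence a compact solution travels to the left with speed bounded from below, and it outruns its own low frequencies. This separation makes the double Duhamel argument of \cite{CKSTT,KV} converge, although the dispersive decay alone is too weak for it. We obtain finite mass, spatial decay, and $\lambda(t)\sim1$.

Secondly, we use the transverse momentum $\int\partial_{x_1}^{-1}u\,\nabla_yu$, which is familiar from virial identities for Kadomtsev-Petviashvili equations \cite{Sa}. There are two obstacles. The momentum may be infinite, so the frequencies $|\xi_1|\le\epsilon$ must be removed. Also, the path $\bar z(t)$ is an unknown Lipschitz curve, so no fixed weight stays with the solution. We take as weight the Brenier potential of a density built from the occupation measure of $\bar z$. This use of optimal transport comes from Serre's work on divergence-free positive tensors \cite{Ser}. The resulting estimate shows that $\bar z$ spreads out, and spreading in turn reduces the truncation error. Two rounds of this feedback force $\bar z$ to spread faster than a Lipschitz curve can.

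\begin{remark}
\begin{itemize}
\item[(i)] The focusing threshold is sharp, since $W$ does not scatter.
\item[(ii)] The argument is by contradiction and gives no explicit bound for $C(E)$.
\item[(iii)] Our results concern the quintic equation only. The quadratic equation in $\R^3$ has solitons of arbitrarily small $H^1$ norm, so Theorem \ref{main} has no counterpart for it in the energy space.
\end{itemize}
\end{remark}

\subsection{Organization}
Section \ref{prelim} contains the linear estimates, the local theory and the variational inequalities. In Section \ref{reduction} we deduce Theorem \ref{main} and Corollary \ref{cor} from Theorem \ref{rigid}. Section \ref{decay} establishes the decay of compact solutions, and Section \ref{morawetz} completes the proof of Theorem \ref{rigid}. The linear estimates are proved in Appendix \ref{appA}, and the local theory and the conservation laws in Appendix \ref{appB}.

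\subsection{Notation and preliminaries}
We write $\partial_1=\partial_{x_1}$, $\xi=(\xi_1,\eta)$, $\|\cdot\|_p=\|\cdot\|_{L^p}$ and $\jb{a}=(1+|a|^2)^{1/2}$. For $a>0$ we put $[a]=\min(a,1/a)$, so that $[a][b]\le[ab]$. The $L^2$ product is $(\cdot,\cdot)$, and the Fourier transform is unitary. The norm of $L^1_{x_1}L^2_{y,t}$ on $\R^3\times I$ is denoted by $\|\cdot\|_{\N(I)}$.

Fix an even function $\varphi\in C_c^\infty(-2,2)$ with $0\le\varphi\le1$ and $\varphi=1$ on $[-1,1]$, such that $\sqrt{1-\varphi}$ is smooth. The letters $K,L,N$ denote dyadic numbers. We set
\[
f_{\le N}=\varphi(|D|/N)f,\qquad f_{>N}=f-f_{\le N},\qquad f_N=P_Nf=f_{\le N}-f_{\le N/2}.
\]
The corresponding projections in the variable $x_1$ alone are $P^1_{\le L}$ and $P^1_L$.

\section{Preliminary results and local theory}\label{prelim}

\subsection{Linear and nonlinear estimates}
Let $k^j_N(x,t)$ denote the kernel of $\partial_1^jP_NS(t)$ or of $\partial_1^jP_N^2S(t)$. Let $k_{N,L}$ be the kernel of $\partial_1P_NP^1_LS(t)$.

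\begin{lemma}\label{kernel}
There is $C_1\ge1$ such that the following estimates hold.
\begin{itemize}
\item[(i)] $|k_N^0|\lesssim N^3\jb{N^3t}^{-1}$, and $|k^j_N|\lesssim N^{3+j}\jb{N^3t}^{-4/3}$ for $j=1,2$.
\item[(ii)] If $|x|\ge C_1N^2|t|$ or $|x|\le N^2|t|/C_1$, then
\[
|k^j_N|\lesssim N^{3+j}(1+N|x|+N^3|t|)^{-100}.
\]
\item[(iii)] If $L\le N/100$ and $\Lambda=\jb{LN^2t}$, then
\[
|k_{N,L}|\lesssim L^2N^2\Lambda^{-3/2}\min\big(1,\Lambda/(N|y|)\big).
\]
\end{itemize}
\end{lemma}

\begin{lemma}\label{linear}
If $v(t)=S(t)f+\int_{t_0}^tS(t-s)F(s)\dd s$, where $t_0$ is a point or an endpoint of $I$, then
\begin{equation}\label{lin}
\|v\|_{X(I)}\lesssim\|\nabla f\|_2+\|F\|_{\N(I)}.
\end{equation}
Moreover,
\begin{equation}\label{refined}
\|S(t)f\|_{Z(\R)}\lesssim\|\nabla f\|_2^{7/8}\Big(\sup_NN^{-1/2}\|S(t)f_N\|_{L^\infty_{x,t}}\Big)^{1/8}.
\end{equation}
\end{lemma}

Both lemmas are proved in Appendix \ref{appA}. Next we define
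\[
G_N(f)=f^5-(f_{\le N/64})^5,\qquad b_K(f)=K^{-1/2}\|f_K\|_\infty\lesssim\|\nabla f_K\|_2.
\]
By Fourier support considerations, $P_N(f^5)=P_NG_N(f)$.

\begin{lemma}\label{L1}
For $f\in\dot H^1$,
\[
N^{1/2}\|G_N(f)\|_1\lesssim\|\nabla f\|_2^2\,\sup_K\,[K/N]^{1/4}b_K(f)^3\lesssim\|\nabla f\|_2^5.
\]
\end{lemma}
\begin{proof}
Assume $\|\nabla f\|_2=1$. Interpolation between $L^2$ and $L^\infty$ gives
\begin{equation}\label{interp}
\|f_K\|_5\lesssim K^{-1/10}b_K^{3/5},\qquad\|f_K\|_8\lesssim K^{1/8}b_K^{3/4}.
\end{equation}
Since $\|G_N\|_1\lesssim\|f_{>N/64}\|_5^5+\|f_{>N/64}\|_2\|f_{\le N/64}\|_8^4$, we get
\[
N^{1/2}\|G_N\|_1\lesssim\Big(\sum_K[K/N]^{1/10}b_K^{3/5}\Big)^5+\Big(\sum_K[K/N]^{1/8}b_K^{3/4}\Big)^4.
\]
Half of each power of $[K/N]$ suffices to sum the series.
\end{proof}

\subsection{Local theory and localized conservation laws}
The following two results are proved in Appendix \ref{appB}.

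\begin{prop}\label{lwp}
\begin{itemize}
\item[(i)] Each $u_0\in\dot H^1$ generates a unique maximal solution, defined on an interval $(T_-,T_+)$. For small data, $\|u\|_{X(\R)}\lesssim\|\nabla u_0\|_2$.
\item[(ii)] If $\|u\|_{Y([0,T_+))}<\infty$, then $T_+=\infty$ and $S(-t)u(t)$ converges in $\dot H^1$ as $t\to\infty$. Every element of $\dot H^1$ is such a limit for some solution defined near $+\infty$. The same holds for negative times.
\item[(iii)] Let $\tilde u$ solve \eqref{ZK} on $I\ni t_0$ with an additional source $F$, and let $\|\tilde u\|_{Y(I)}\le A$. If
\[
\delta:=\|F\|_{\N(I)}+\|f-\tilde u(t_0)\|_{\dot H^1}\le\delta_0(A),
\]
then the solution with $u(t_0)=f$ exists on $I$, and $\|u-\tilde u\|_{X(I)}\le C(A)\delta$.
\item[(iv)] If $0\in I$, $\|\nabla u_0\|_2\le A$ and $\|S(t)u_0\|_{Z(I)}\le\delta_1(A)$, then $u$ exists on $I$ and $\|u\|_{Y(I)}\le C(A)$.
\end{itemize}
\end{prop}

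\begin{lemma}\label{flux}
Let $u$ be a solution and $w=\Delta u+\mu u^5$. Then $E(u(t))$ is constant. For $\phi(x_1)=\tanh((x_1-a)/R)$, the function $t\mapsto\int e(u)\phi$ is locally absolutely continuous, and
\begin{equation}\label{eflux}
\frac{d}{dt}\int e(u)\phi=-\int\Big(\tfrac12w^2+|\nabla\partial_1u|^2-5\mu u^4(\partial_1u)^2\Big)\phi'+\frac12\int(\partial_1u)^2\phi'''.
\end{equation}
If $u$ is bounded in $\dot H^1$, then
\begin{equation}\label{mflux}
\Big|\int\big(u^2(x,t)-u^2(x,t')\big)\varphi(|x|/R)\dd x\Big|\lesssim\frac{|t-t'|}{R}.
\end{equation}
In particular, $\|u(t)\|_2\in[0,\infty]$ is then constant.
\end{lemma}

\subsection{Variational estimates}
When $\mu=1$, we have $\|\nabla W\|_2^2=\|W\|_6^6=3E_*$, and the sharp Sobolev inequality \cite{Ta} reads $\|f\|_6^6\le(3E_*)^{-2}\|\nabla f\|_2^6$. Thus $\|\nabla f\|_2\le\|\nabla W\|_2$ implies $\|f\|_6^6\le\|\nabla f\|_2^2$, and therefore
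\begin{equation}\label{trap}
\|\nabla f\|_2^2\le3E(f).
\end{equation}
For both signs, then, \eqref{trap} holds on $\A$, and $\A$ is invariant under the flow. Rescaling the coordinates separately in the Sobolev inequality gives
\begin{equation}\label{aniso}
\|f\|_6^6\le3E(W)^{-2}\,\|\partial_1f\|_2^2\,\|\partial_\theta f\|_2^2\,\|\partial_{\theta^\perp}f\|_2^2,
\end{equation}
where $(\theta,\theta^\perp)$ is any orthonormal basis of the $y$-plane.

\begin{lemma}\label{var}
Let $\mu=1$ and $f\in\A$.
\begin{itemize}
\item[(i)] If $h\in\dot H^1$ and $(\nabla h,\nabla f)=0$, then
\[
\int|\nabla h|^2-5f^4h^2\ge\frac{2(E_*-E(f))}{3E_*}\|\nabla h\|_2^2.
\]
\item[(ii)] $\|\partial_1f\|_2\|\partial_\theta f\|_2\le E(f)$ for every unit vector $\theta\in\R^2$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Normalize $h$ so that $\|\nabla h\|_2^2=3E_*-\|\nabla f\|_2^2$. Then $\|\nabla(f\pm h)\|_2^2=3E_*$, so $E(f\pm h)\ge E_*$ by \eqref{trap}. Averaging over the two signs, and discarding the nonpositive terms of order four and six in $h$, we get
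\[
E_*\le E(f)+\frac12\int\big(|\nabla h|^2-5f^4h^2\big).
\]
The claim follows because $\|\nabla h\|_2^2\le3E_*$.

(ii) Put $p(f)=\|\partial_1f\|_2\|\partial_\theta f\|_2$. If $p(f)\le E_*$, then \eqref{aniso} gives
\[
E(f)\ge\tfrac12\big(\|\partial_1f\|_2^2+\|\partial_\theta f\|_2^2\big)\ge p(f).
\]
If $p(f)>E_*$, choose $s\in(0,1)$ with $p(sf)=E_*$. Since $s\mapsto E(sf)$ is increasing on $[0,1]$, the previous case yields $E_*\le E(sf)\le E(f)$, a contradiction.
\end{proof}

\section{Reduction to compact solutions: Proof of Theorem \ref{main}}\label{reduction}

In this section we assume Theorem \ref{rigid}. Let $E_c$ be the supremum of the numbers $E_0<E_*$ such that the maximal solutions with data in $\A\cap\{E\le E_0\}$ have uniformly bounded $Y$ norm. By \eqref{trap} and the small data theory, $E_c>0$. We suppose that $E_c<E_*$ and seek a contradiction.

\begin{lemma}\label{PS}
Let $u_k$ be maximal solutions with $u_k(0)\in\A$ and $\limsup E(u_k)\le E_c$. Assume that their $Y$ norms on $\{t\ge0\}$ and on $\{t\le0\}$ both tend to infinity. Then, after translations and rescalings, a subsequence of $u_k(0)$ converges in $\dot H^1$.
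\end{lemma}
\begin{proof}
We pass to subsequences without comment. By Proposition \ref{lwp}(iv) and \eqref{refined}, after translating and rescaling there are times $t_k$ such that $S(-t_k)u_k(0)\rightharpoonup f\ne0$ in $\dot H^1$. We may assume that $t_k\equiv0$ or $t_k\to\pm\infty$, and we call the limit $t_*$. Write $u_k(0)=S(t_k)f+r_k$. Let $U$ be the solution with $\|U(t_k)-S(t_k)f\|_{\dot H^1}\to0$. Then
\begin{gather*}
\|\nabla u_k(0)\|_2^2=\|\nabla f\|_2^2+\|\nabla r_k\|_2^2+o(1),\\
E(u_k)=E(U)+E(r_k)+o(1).
\end{gather*}
The second identity follows from the Brezis-Lieb lemma if $t_*=0$, and from $\|S(t_k)f\|_6\to0$ otherwise. By \eqref{trap}, $U(t_k)$ and $r_k$ belong to $\A$ for large $k$, and $E(U)>0$.

Suppose that $\inf_k\|\nabla r_k\|_2>0$. Then $E(U)$ and $\limsup E(r_k)$ are less than $E_c$. Hence $U$, and the solutions $V_k$ with $V_k(t_k)=r_k$, are bounded in $X(\R)$. By the Aubin-Lions lemma, $V_k\to V$ and $\nabla V_k\to\nabla V$ in $L^2_{\rm loc}(\R^4)$, and $V_k(t)\rightharpoonup V(t)$ for each $t$. Moreover $V\in Y(\R)$.

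Test Duhamel's formula for $V_k$ against $\psi$ with $\widehat\psi\in C_c^\infty(\R^3\setminus\{0\})$. The linear term tends to zero, because $S(-t_k)r_k\rightharpoonup0$. By Lemmas \ref{kernel}(i) and \ref{L1}, the integrand is $O(\jb{t-s}^{-4/3})$ uniformly in $k$. Dominated convergence gives
\[
V(t)=-\mu\int_{t_*}^tS(t-s)\partial_1(V^5)(s)\dd s.
\]
By \eqref{lin} and \eqref{multi}, $\|V\|_{Y(I)}\lesssim\|V\|_{Y(I)}^5$ on every interval $I$ with endpoint $t_*$. Therefore $V=0$.

The function $U+V_k$ solves \eqref{ZK} with a source bounded by
\[
C(|U|+|V_k|)^3\big(|V_k\,\partial_1U|+|U\,\partial_1V_k|\big).
\]
Now $V_k$ and $\partial_1V_k$ are bounded in $L^4_{\rm loc}$ and tend to zero in $L^2_{\rm loc}$, so they tend to zero in $L^{16/5}_{\rm loc}$. Approximate $U$ in $Z$, and $\partial_1U$ in $L^4$, by bounded functions with compact support. It follows that $V_k\partial_1U$ and $U\partial_1V_k$ tend to zero in $L^{16/7}_{x_1}L^{16/5}_{y,t}$. By H\"older's inequality, the source tends to zero in $\N(\R)$. Proposition \ref{lwp}(iii) then bounds $\|u_k\|_{Y(\R)}$, contrary to the hypothesis.

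Thus $r_k\to0$. If $t_*=\pm\infty$, then $\|S(t)u_k(0)\|_{Z(\pm t\ge0)}\to0$, which contradicts Proposition \ref{lwp}(iv). Hence $t_*=0$ and $u_k(0)\to f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\K$ be the set of $f\in\A$ with $E(f)=E_c$ whose solution has infinite $Y$ norm in both time directions. By the definition of $E_c$, there is a sequence as in Lemma \ref{PS}, after a time translation. By Proposition \ref{lwp}(iii), every limit given by that lemma lies in $\K$. Hence $\K$ is nonempty, invariant under the flow, and compact modulo translations and scaling.

For $f\ne0$, define $\lambda(f)>0$ by $\|e^{\lambda^2\Delta}\nabla f\|_2=\frac12\|\nabla f\|_2$. This is a continuous function of $f$. The set
\[
\K_0=\{f\in\K:\lambda(f)=1\text{ and }|e^\Delta f|\text{ is maximal at }0\}
\]
is compact, and it meets the orbit of each element of $\K$ under translations and scaling. Let $u$ be a solution with data in $\K$, and put $\lambda(t)=\lambda(u(t))$.

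\underline{\bf Step 1: $u$ is global.} Solutions with data in $\K_0$ have a common interval of existence. So if $T_+<\infty$, then $\lambda(t)^3\lesssim T_+-t$, and consequently $u(t)\to0$ in $L^2_{\rm loc}$ as $t\to T_+$. By \eqref{mflux}, $\int u^2(x,0)\varphi(|x|/R)\dd x\lesssim T_+/R$ for all $R$. This gives $u(0)=0$, which is impossible. The same argument applies to $T_-$.

\underline{\bf Step 2: bounded scale.} Given times $t_k$, translate and rescale $u$ so that $u(t_k)$ becomes an initial condition in $\K_0$. A subsequence of the resulting solutions converges in $C_{\rm loc}(\R;\dot H^1)$ to a solution $\tilde u$ with data in $\K_0$, which is global by Step 1. Thus, locally uniformly in $t$,
\begin{equation}\label{scales}
\lambda\big(t_k+\lambda(t_k)^3t\big)/\lambda(t_k)\to\lambda(\tilde u(t))>0.
\end{equation}
It follows that $\lambda(t)^3=o(|t|)$ as $|t|\to\infty$. Otherwise we could choose $|t_k|\to\infty$ with $t_k/\lambda(t_k)^3$ bounded, and \eqref{scales} would fail at $t=-t_k/\lambda(t_k)^3$.

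We may therefore let $t_k$ be a maximum point of $\lambda(t)^3-|t|/k$. Then $\lambda(t)^3\le\lambda(t_k)^3+|t-t_k|/k$ for all $t$, and \eqref{scales} gives $\lambda(\tilde u(t))\le1$. So $\tilde u$ is a compact solution, which contradicts Theorem \ref{rigid}.

We conclude that $E_c=E_*$. The theorem now follows from Proposition \ref{lwp}(ii), \eqref{lin} and \eqref{multi}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In (i) we may replace $u(t)$ by $S(t)u_\pm$. The decay in $L^6$ follows from Lemma \ref{kernel}(i) and density. For $a\in\R^3$, the operators $S(-t)e^{ia\cdot x/t}S(t)$ converge strongly to $e^{-ia\cdot\nabla\omega(D)}$. By L\'evy's continuity theorem, the distribution of $x/t$ under $|\nabla S(t)u_+|^2\dd x$ converges to the distribution of $-\nabla\omega$ under $|\xi|^2|\widehat{u_+}|^2\dd\xi$. The quadratic form
\[
\sigma\cdot\nabla\omega=\sigma_1(3\xi_1^2+|\eta|^2)+2\xi_1(\sigma_2\xi_2+\sigma_3\xi_3)
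\]
has level sets of measure zero, which gives the formula. The form is nonnegative exactly under the stated condition on $\sigma$, and every small $u_+$ occurs by Proposition \ref{lwp}(ii).

For (ii), split $\R$ into finitely many intervals on which $\|u\|_Y$ is small. Applying \eqref{lin} and \eqref{multi} to difference quotients, we obtain $\partial^\alpha u\in X(\R)$ for $|\alpha|\le m$ by induction on $|\alpha|$.
\end{proof}

\section{Propagation and decay of compact solutions}\label{decay}

From now on, $u$ is a compact solution with $u(0)\in\A$ and energy $E>0$. Constants may depend on $u$. We write $G_N=G_N(u)$ and $b_N=\sup_tb_N(u(t))$. Compactness and $\lambda\le1$ imply that $b_N\to0$ as $N\to0$, and that
\begin{equation}\label{tight}
\tau(r):=\sup_{t,N}N^{-1/2}\|u_N(t)\|_{L^\infty(|x-z(t)|>r)}\to0\qquad\text{as }r\to\infty.
\end{equation}

\subsection{Motion to the left}

\begin{lemma}\label{ball}
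There are $c_0,C>0$ such that
\[
z_1(t+s)\le z_1(t)-c_0s+C\qquad\text{for all }t\in\R,\ s\ge0.
\]
\end{lemma}
\begin{proof}
Fix $t_0$ and set $a=z_1(t_0)$ and $B(t)=\int e(u)\tanh((x_1-a)/R)\dd x$. If $R$ is large, independently of $t_0$, compactness gives
\begin{equation}\label{center}
\big|B(t)-E\tanh\big((z_1(t)-a)/R\big)\big|\le E/10\qquad\text{for all }t.
\end{equation}
Let $\chi=\operatorname{sech}((x_1-a)/R)$ and $h=\chi\partial_1u$. By \eqref{eflux} and integration by parts, for almost every $t$,
\begin{gather*}
RB'(t)\le-\int\big(|\nabla h|^2-5\mu u^4h^2\big)+CR^{-2},\\
(\nabla h,\nabla u)=\int\chi'\Big((\partial_1u)^2-\tfrac12|\nabla u|^2\Big)=O(R^{-1}).
\end{gather*}
When $\mu=1$, we apply Lemma \ref{var}(i) to the component of $h$ orthogonal to $u$ in $\dot H^1$. For both signs we obtain
\[
RB'\le-c\|\nabla h\|_2^2+CR^{-2}.
\]

Suppose that $|B(t)|\le E/2$. Then $|z_1(t)-a|\le R$ by \eqref{center}. Since $\partial_1f\ne0$ for all $f\in\K_0$, there is a constant $A$ such that $\|\partial_1u\|_{L^2(|x-z|<A\lambda)}\gtrsim1$. For $R\ge A$, the Sobolev and H\"older inequalities give $\|\nabla h\|_2\gtrsim\|h\|_6\gtrsim\lambda^{-1}\ge1$. Fixing $R$ large, we conclude that $B'\le-c/R$ almost everywhere on $\{|B|\le E/2\}$.

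Since $|B(t_0)|\le E/10$, we have $B\le E/2$ for $t\ge t_0$, and $B\le-E/2$ for $t\ge t_0+ER/c$. By \eqref{center}, $z_1(t)\le a+R$ in the first range and $z_1(t)\le a-R/4$ in the second. Iteration completes the proof.
\end{proof}

\subsection{Duhamel formulas}
Approximate $\K_0$ by finitely many test functions, and use $\lambda\le1$ and Lemma \ref{kernel}(i). This shows that $S(-t)u(t)\rightharpoonup0$ as $|t|\to\infty$. Hence, as weak limits in $L^2$,
\begin{equation}\label{duh}
u_N(t)=\mu\int_t^{\pm\infty}S(t-s)\partial_1P_N(u^5)(s)\dd s.
\end{equation}
Let $G$ stand for $u^5$ or $G_N$; the choice may vary with time. The forward formula gives
\begin{equation}\label{single}
|u_N(x,t)|\le\int_0^\infty\!\!\int|k_N^1(x-x',-s)|\,|G(x',t+s)|\dd x'\dd s.
\end{equation}
Pairing the forward formula with the backward one gives
\begin{equation}\label{double}
\|u_N(t)\|_2^2\le\int_0^\infty s\,\sup_{t'}\iint|k_N^2(x-x',s)|\,|G(x,t'+s)|\,|G(x',t')|\dd x\dd x'\dd s.
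\end{equation}

\begin{lemma}\label{env}
We have $b_N\lesssim N^{1/4}$. If $\inf_t\lambda(t)>0$, then $b_N\lesssim[N]^{1/4}$.
\end{lemma}
\begin{proof}
By \eqref{single} and Lemmas \ref{kernel}(i) and \ref{L1},
\[
b_N\le C\sup_K\,[K/N]^{1/4}b_K^3.
\]
Since $[a][b]\le[ab]$, the finite quantity $\beta_N=\sup_K[K/N]^{1/4}b_K$ obeys the same bound. Let $\mathcal B=\{K:Cb_K^2>1/2\}$. The terms with $K\notin\mathcal B$ contribute at most $\beta_N/2$, so
\[
b_N\le\beta_N\lesssim\sup_{K\in\mathcal B}\,[K/N]^{1/4}.
\]
The set $\mathcal B$ is bounded away from zero. It is also bounded above if $\inf\lambda>0$.
\end{proof}

\subsection{Decay on half-spaces and finite mass}

\begin{lemma}\label{half}
For all $t\in\R$ and $r\ge0$,
\[
\int_{|x_1-z_1(t)|>r}|u(x,t)|^5\dd x\lesssim\jb{r}^{-1}.
\]
\end{lemma}
\begin{proof}
By \eqref{interp} and Lemma \ref{env}, $u$ is bounded in $L^5$. The function $u(-x,-t)$ is also a compact solution, so it suffices to bound
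\[
g(r)=\sup_t\int_{x_1>z_1(t)+r}|u|^5\dd x.
\]
Let $r$ be large and $x_1>z_1(t)+r$. Put $s_0=\infty$ if $C_1N^2\le c_0$, and $s_0=r/(4C_1N^2)$ otherwise. In \eqref{single} we take $G=u^5$ for $s\le s_0$ and $G=G_N$ for $s>s_0$.

By Lemmas \ref{kernel}(i) and \ref{L1}, the times $s>s_0$ contribute $O(N^{1/2}(Nr)^{-1/3})$. They occur only when $N\gtrsim1$. For $s\le s_0$, the region $x_1'>z_1(t+s)+r/2$ contributes $O(Ng(r/2))$. On its complement, Lemma \ref{ball} gives
\[
x_1-x_1'\ge r/4+c_0s\ge C_1N^2s.
\]
By Lemma \ref{kernel}(ii), this last part is $O(N^3\jb{Nr}^{-99})$. Together with \eqref{tight}, these bounds yield
\[
|u_N(x,t)|\lesssim\min\big(Ng(r/2),N^{1/2}\tau(r)\big)+\min(N^2,N^{1/6})\,r^{-1/3}.
\]
We interpolate with $\|u_N\|_2\lesssim N^{-1}$ and sum over $N$:
\begin{align*}
g(r)^{1/5}&\lesssim\sum_N\min\big(N^{1/5}g(r/2)^{3/5},N^{-1/10}\tau(r)^{3/5}\big)+r^{-1/5}\\
&\lesssim\tau(r)^{2/5}g(r/2)^{1/5}+r^{-1/5}.
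\end{align*}
Thus $g(r)\le\frac14g(r/2)+C/r$ for large $r$, and the lemma follows.
\end{proof}

\begin{prop}\label{mass}
We have $\|u_N(t)\|_2\lesssim[N]$ and $\inf_t\lambda(t)>0$. Moreover, $z$ may be chosen Lipschitz.
\end{prop}
\begin{proof}
The bound is clear for $N\gtrsim1$. For small $N$, we use \eqref{double} with $G=u^5$. Suppose that $s$ is large, $|x_1-z_1(t'+s)|\le c_0s/4$ and $|x_1'-z_1(t')|\le c_0s/4$. Then $|x-x'|\ge c_0s/4\ge C_1N^2s$ by Lemma \ref{ball}, and Lemma \ref{kernel}(ii) applies. On the remaining region we use Lemmas \ref{kernel}(i) and \ref{half}. Hence
\[
\|u_N(t)\|_2^2\lesssim N^5\int_0^\infty s\Big(\jb{Ns}^{-100}+\jb{s}^{-1}\jb{N^3s}^{-4/3}\Big)\dd s\lesssim N^2.
\]

If $\lambda(t_k)\to0$, then $\|u_N(t_k)\|_2\to0$ for each $N$, by compactness. Dominated convergence gives $\|u(t_k)\|_2\to0$, which contradicts conservation of mass. So $\inf\lambda>0$.

The functions $u(\cdot+z(t),t)$ now lie in a compact subset of $\dot H^1\setminus\{0\}$. By the local theory, the same is true of $u(\cdot+z(t),t+s)$ for $t\in\R$ and $|s|$ small. Therefore $|z(t+s)-z(t)|\lesssim1+|s|$. We replace $z$ by its piecewise linear interpolant at the integers.
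\end{proof}

\subsection{Decay in all directions and gain of regularity}

\begin{prop}\label{tails}
The solution $u$ is bounded in $H^1\cap L^{10}$. For all $t$, $N$ and $r\ge0$,
\begin{gather*}
\int_{|x-z(t)|>r}\big(|u|^5+u^4|\nabla u|\big)\dd x\lesssim\jb{r}^{-1},\\
\int_{|x-z(t)|>r}|G_N|\dd x\lesssim\jb{N}^{-7/6}\jb{r}^{-1}.
\end{gather*}
\end{prop}
\begin{proof}
Let $U=\sum_K|u_K|$ and $q(r)=\sup_t\|U(t)\|^4_{L^8(|x-z(t)|>r)}$. By \eqref{interp} and Lemma \ref{env}, $\|u_K\|_8\lesssim[K]^{1/16}$. So $q$ is bounded, and $q(r)\to0$ as $r\to\infty$ by \eqref{tight}. Since $|G_N|\lesssim|u_{>N/64}|U^4$,
\begin{equation}\label{GN}
\|G_N(t)\|_{L^1(|x-z(t)|>r)}\lesssim\|u_{>N/64}(t)\|_2\,q(r)\lesssim\jb{N}^{-1}q(r).
\end{equation}
In particular $\|u_N\|_\infty\lesssim1$ by \eqref{single}. Interpolation with $\|u_N\|_2\lesssim[N]$ gives the bound in $L^{10}$.

Let $r$ be large, $|x-z(t)|>r$ and $s_0=\delta r\jb{N}^{-2}$, where $\delta$ is a small constant. If $s\le s_0$ and $|x'-z(t+s)|\le r/2$, then $|x-x'|\ge r/4\ge C_1N^2s$. Thus \eqref{single} with $G=G_N$ gives
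\[
|u_N(x,t)|\lesssim\frac{N}{\jb N}\Big(q(r/2)+\jb{Nr}^{-99}+\jb{N^3s_0}^{-1/3}\Big)\lesssim q(r/2)+r^{-1/3}.
\]
Interpolating with $\|u_N\|_2\lesssim[N]$ and summing, we get $q(r)\lesssim q(r/2)^3+r^{-1}$. Since $q(r)\to0$, it follows that $q(r)\lesssim\jb r^{-1}$. The first estimate is then a consequence of the Cauchy-Schwarz inequality.

Finally, let $N$ be large, and use \eqref{double} with $G=G_N$. Suppose that $N^2s$ is large and that $x$ and $x'$ are within distance $\delta N^2s$ of $z(t'+s)$ and $z(t')$, respectively. Then $|x-x'|\le N^2s/C_1$, and Lemma \ref{kernel}(ii) applies. Elsewhere we use Lemma \ref{kernel}(i) and \eqref{GN}. This yields
\[
\|u_N(t)\|_2^2\lesssim N^3\int_0^\infty s\,\jb{N^3s}^{-4/3}\jb{N^2s}^{-1}\dd s\lesssim N^{-7/3}.
\]
Inserting this bound in \eqref{GN} proves the second estimate.
\end{proof}

\section{A transverse Morawetz estimate: Proof of Theorem \ref{rigid}}\label{morawetz}

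For dyadic $\epsilon\le1/4$, the error caused by removing the frequencies $|\xi_1|\lesssim\epsilon$ will be measured by
\[
f_\epsilon(t)=\int\big(|u|^5+u^4|\nabla u|\big)\,|P^1_{\le\epsilon}u|\dd x.
\]
If $L\le N/100$, then \eqref{duh}, Lemma \ref{kernel}(iii) and Proposition \ref{tails} give $\|P^1_Lu_N\|_\infty\lesssim L\jb N^{-7/6}$. By Bernstein's inequality and Proposition \ref{mass},
\begin{equation}\label{diag}
\sum_{N<100L}\|P^1_Lu_N\|_\infty\lesssim L^{5/2}.
\end{equation}
Summing these bounds, we obtain, uniformly in $t$,
\begin{equation}\label{crude}
f_\epsilon(t)\lesssim\|P^1_{\le\epsilon}u(t)\|_\infty\lesssim\epsilon\log(1/\epsilon).
\end{equation}

\subsection{The Morawetz estimate}
Let $\Gamma_R(y)=cR^{-2}e^{-\jb{y/R}}$, normalized to have integral one on $\R^2$. For a bounded interval $I$, we define the smoothed occupation density
\[
\rho_I(b)=\int_I\Gamma_R(b-\bar z(t))\dd t,\qquad b\in\R^2.
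\]

We use the following case of the theorems of Brenier \cite{Br} and McCann \cite{Mc}. If $\varrho>0$ is a probability density on $\R^2$ with finite second moment, then there is a convex function $\psi$ whose gradient pushes $\varrho$ forward to the uniform probability on the unit disc. It satisfies $|\nabla\psi|\le1$, and the absolutely continuous part of its Hessian has determinant $\pi\varrho$ almost everywhere. In particular,
\begin{equation}\label{brenier}
\Delta\psi\ge2\sqrt{\pi\varrho}\qquad\text{as measures}.
\end{equation}

\begin{prop}\label{mor}
There is $R_0$ such that, for all $R\ge R_0$, all $\epsilon$ and all $I$,
\[
\|\rho_I\|_{L^2(\R^2)}\lesssim\Phi_I:=\epsilon^{-1}+|I|\big(R^{-3}+\epsilon^3\big)+\int_If_\epsilon(t)\dd t.
\]
\end{prop}
\begin{proof}
\underline{\bf Step 1: the identity.} Let $\psi$ be any convex function on $\R^2$ with $|\nabla\psi|\le1$. Put $a=\psi*\Gamma_R$, so that $a$ is convex and $|\nabla^ja|\lesssim R^{1-j}$ for $j\ge1$. Define
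\[
\mathcal D=\nabla a(y)\cdot\nabla_y+\tfrac12\Delta a(y),\qquad v=\sqrt{1-\varphi(D_1/\epsilon)}\,u,\qquad J(t)=(\partial_1^{-1}v,\mathcal Dv).
\]
Then $|J|\lesssim\epsilon^{-1}$. The operator $\mathcal D$ is antisymmetric and commutes with Fourier multipliers in $x_1$. Hence
\[
\tfrac12J'=-(\Delta_yv,\mathcal Dv)-\mu\big(u^5,\mathcal D(u-P^1_{\le\epsilon}u)\big),
\]
and integration by parts gives
\begin{equation}\label{virial}
\begin{aligned}
\tfrac12J'={}&\int\nabla^2a(\nabla_yv,\nabla_yv)-\frac\mu3\int u^6\Delta a\\
&-\frac14\int v^2\Delta^2a-\mu\big(\mathcal D(u^5),P^1_{\le\epsilon}u\big).
\end{aligned}
\end{equation}
To justify the computation, perform its linear part for $u_{\le K}$, which solves the linear equation with source $-\mu\partial_1(u^5)_{\le K}$. Then let $K\to\infty$, using the bound in $H^1\cap L^{10}$. The second line of \eqref{virial} is $O(R^{-3}+f_\epsilon)$.

\underline{\bf Step 2: positivity.} We claim that
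\begin{equation}\label{pos}
\int\nabla^2a(\nabla_yv,\nabla_yv)-\frac\mu3\int u^6\Delta a\ge c\int u^6\Delta a-C(R^{-3}+\epsilon^3).
\end{equation}
If $\mu=-1$, this follows from the convexity of $a$. Let $\mu=1$, and choose $\delta>0$ with $(1+3\delta)E^2\le E_*^2$. For small $\kappa>0$, take $0\ne\zeta\in C_c^\infty(|y|<1)$ with $0\le\zeta\le1$ and $\int\zeta^6\ge(1-\kappa)\int\zeta^2$. Put $\zeta_{b'}(y)=\zeta((y-b')/(\kappa R))$.

By Lemma \ref{var}(ii), for every unit vector $\theta$,
\[
\|\partial_1(\zeta_{b'}v)\|_2\,\|\partial_{\theta^\perp}(\zeta_{b'}v)\|_2\le E+C_\kappa R^{-1}.
\]
So for $R\ge R_0(\kappa)$, inequality \eqref{aniso} gives
\[
\|\partial_\theta(\zeta_{b'}v)\|_2^2\ge\tfrac{1+2\delta}{3}\|\zeta_{b'}v\|_6^6.
\]
We integrate this against $\Gamma_R(b'-b)\dd b'$. On the support of $\zeta_{b'}$, the ratio $\Gamma_R(b'-b)/\Gamma_R(y-b)$ lies between $e^{-\kappa}$ and $e^\kappa$. Fixing $\kappa$ small, we obtain for all $b$ and $\theta$
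\[
\int\Gamma_R(y-b)(\partial_\theta v)^2\dd x\ge\int\Gamma_R(y-b)\Big(\frac{1+\delta}{3}v^6-\frac{C}{R^2}v^2\Big)\dd x.
\]
The Hessian of $\psi$ equals $H(b)\,\Delta\psi(\mathrm db)$, where $H(b)$ is a nonnegative matrix of trace one. Diagonalizing $H(b)$ and integrating in $b$ gives
\[
\int\nabla^2a(\nabla_yv,\nabla_yv)\ge\frac{1+\delta}{3}\int v^6\Delta a-CR^{-3}.
\]
Finally, $u-v$ is a smooth truncation of $u$ to $|\xi_1|\le2\epsilon$. By \eqref{crude},
\[
\|u-v\|_6^6\lesssim\|u-v\|_\infty^4\lesssim\epsilon^3.
\]
Since $(1+\delta)v^6\ge(1+\delta/2)u^6-C|u-v|^6$, this proves \eqref{pos}.

\underline{\bf Step 3: choice of the weight.} By compactness, $\int u^6\,\Gamma_R(y-b)\dd x\gtrsim\Gamma_R(\bar z(t)-b)$. Integrating \eqref{virial} over $I$, we therefore get
\[
\int\rho_I(b)\,\Delta\psi(\mathrm db)\lesssim\Phi_I,
\]
with a constant independent of $\psi$. It remains to choose $\psi$ as in \eqref{brenier}, with $\varrho=\rho_I^2/\|\rho_I\|_2^2$.
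\end{proof}

\subsection{Spreading of the path}
For a bounded function $f$ of time, let $\M f=\limsup_{T\to\infty}T^{-1}\int_0^Tf$. This functional is monotone and subadditive, and it is unchanged if $f$ is replaced by a moving average. We measure the spreading of $\bar z$ by
\[
h(T)=\M\Big(t\mapsto\frac1T\int_0^T\frac{\mathrm ds}{\jb{\bar z(t+s)-\bar z(t)}}\Big)\le1.
\]
The first lemma shows that a small truncation error forces the path to spread.

\begin{lemma}\label{stepA}
Suppose that $\M f_\epsilon\lesssim\epsilon^\gamma$ for some $\gamma\in(0,3]$. Then $\gamma\le3/2$. If $\gamma<3/2$, then $h(T)\lesssim T^{-\gamma/(1+\gamma)}$ for all $T>0$.
\end{lemma}
\begin{proof}
Let $T$ be large, and set
\[
p=\frac{1}{1+\gamma},\qquad\epsilon\sim T^{-p},\qquad R=T^{(1-p)/3},\qquad I=[t,t+2T].
\]
Regarding $\Phi_I$ as a function of $t$, we have $\M\Phi_I\lesssim T^p$. Let
\[
m(r)=T^{-2}\big|\{(s,s')\in I^2:|\bar z(s)-\bar z(s')|\le r\}\big|\le4.
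\]
For $r\ge R$, Young's inequality and Proposition \ref{mor} give
\begin{equation}\label{pairs}
m(r)\lesssim T^{-2}\iint_{|b-b'|\le3r}\rho_I(b)\rho_I(b')\dd b\dd b'\lesssim(r\Phi_I/T)^2.
\end{equation}
Since $\bar z$ is Lipschitz, $m(R)\gtrsim R/T$. Hence $\Phi_I\gtrsim(T/R)^{1/2}=T^{(2+p)/6}$ for every $t$. It follows that $p\ge2/5$, that is, $\gamma\le3/2$.

Now assume $p>2/5$. By \eqref{crude}, $\Phi_I\lesssim T^p+T^{1-p}\log T$, and so $R^2\Phi_I\lesssim T$ for every $t$. Using \eqref{pairs} and $m\le4$, we get
\[
\frac1{T^2}\iint_{I^2}\frac{\mathrm ds\dd s'}{\jb{\bar z(s)-\bar z(s')}}\lesssim m(R)+\sum_{j\ge1}\frac{m(2^jR)}{2^jR}\lesssim\frac{\Phi_I}{T}.
\]
Applying $\M$ gives $h(T)\lesssim T^{p-1}$. For bounded $T$ the estimate is trivial.
\end{proof}

Conversely, spreading reduces the truncation error. The reason is that waves with small $|\xi_1|$ move slowly in $y$, so the solution leaves them behind.

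\begin{lemma}\label{stepB}
Suppose that $h(T)\lesssim T^{-\alpha}$ for all $T>0$, where $\alpha\in(0,1)\setminus\{1/2\}$. Let $\vartheta\in(0,1]$ satisfy $\vartheta(1-\alpha)<1/2$ and $2\vartheta\alpha<7/6$. Then
\[
\M f_\epsilon\lesssim\epsilon^{\,1+\vartheta\min(\alpha,\,3\alpha-1)}.
\]
\end{lemma}
\begin{proof}
Write $F=|u|^5+u^4|\nabla u|$ and $d=|\bar z(t+s)-\bar z(t)|$. If $x=(x_1,y)$ is within $d/4$ of $z(t)$, and $x'=(x_1',y')$ is within $d/4$ of $z(t+s)$, then $|y-y'|\ge d/2$. So Proposition \ref{tails} gives, for $\Lambda\ge1$,
\begin{multline*}
\iint F(x,t)\,|G_N(x',t+s)|\min\Big(1,\frac{\Lambda}{N|y-y'|}\Big)\dd x\dd x'\\
\lesssim\jb N^{-7/6}\min\Big(1,\frac{1+\Lambda/N}{\jb d}\Big).
\end{multline*}
Let $L\le N/100$. We insert the forward formula \eqref{duh} for $P^1_Lu_N$, apply Lemma \ref{kernel}(iii), and split the time integral according to the dyadic size $\Lambda$ of $\jb{LN^2s}$. This yields
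\[
\M\int F|P^1_Lu_N|\dd x\lesssim\frac{L}{\jb N^{7/6}}\sum_{\Lambda\ge1}\Lambda^{-1/2}\min\Big(1,\frac{\Lambda\jb N}{N}\,h\Big(\frac{\Lambda}{LN^2}\Big)\Big).
\]
Here and below, subadditivity of $\M$ applies because the series converge uniformly in $t$. Using $\min(1,a)\le a^\vartheta$ and $\vartheta(1-\alpha)<1/2$, we bound the right-hand side by
\[
CL^{1+\vartheta\alpha}N^{\vartheta(2\alpha-1)}\jb N^{\vartheta-7/6}.
\]
Since $2\vartheta\alpha<7/6$, the sum over $N\ge100L$ is $O(L^{1+\vartheta\min(\alpha,3\alpha-1)})$. The terms $N<100L$ are covered by \eqref{diag}. Summing over $L\le\epsilon$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Suppose that a compact solution with $u(0)\in\A$ exists. By \eqref{crude}, $\M f_\epsilon\lesssim\epsilon^{9/10}$, so Lemma \ref{stepA} gives $h(T)\lesssim T^{-9/19}$. Lemma \ref{stepB} with $\alpha=9/19$ and $\vartheta=9/10$ then yields
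\[
\M f_\epsilon\lesssim\epsilon^{131/95}\le\epsilon^{4/3}.
\]
A second application of Lemma \ref{stepA} gives $h(T)\lesssim T^{-4/7}$. Since $3/7<1/2$ and $8/7<7/6$, Lemma \ref{stepB} applies with $\alpha=4/7$ and $\vartheta=1$. Thus
\[
\M f_\epsilon\lesssim\epsilon^{11/7}.
\]
As $11/7>3/2$, this contradicts Lemma \ref{stepA}.
\end{proof}

\appendix
\section{Linear estimates}\label{appA}

\begin{proof}[Proof of Lemma \ref{kernel}]
By scaling, we take $N=1$. Part (ii) follows by integration by parts, because $|\nabla\omega|\sim1$ for $|\xi|\sim1$.

Let $L\le1/100$ and substitute $\xi_1=L\zeta$. Then $t\omega=Lt(\zeta|\eta|^2+L^2\zeta^3)$, with $|\zeta|\sim|\eta|\sim1$. The function in parentheses has Hessian determinant $8\zeta(3L^2\zeta^2-|\eta|^2)$, which is bounded away from zero. By stationary phase, the kernel of $\partial_1^jP_1P^1_LS(t)$ is $O(L^{1+j}\jb{Lt}^{-3/2})$. If $|y|\gg\jb{Lt}$, integration by parts in $\eta$ shows that it is $O(L^{1+j}|y|^{-100})$. This proves (iii).

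For $L\sim1$, as in \cite{LS}, we compute the $\eta$ integral in the kernel of $P^1_LS(t)$ exactly. What remains is $t^{-1}$ times an integral over $|\xi_1|\sim1$ with phase
\[
x_1\xi_1+t\xi_1^3-\frac{|y|^2}{4t\xi_1}.
\]
The third derivative of the phase is $6t+3|y|^2/(2t\xi_1^4)$, which has modulus at least $6|t|$. Van der Corput's lemma gives the bound $|t|^{-4/3}$, and $\partial_1^jP_1$ is bounded on $L^\infty$. Summing $L^{1+j}\jb{Lt}^{-4/3}$ over $L\lesssim1$ proves (i).
\end{proof}

\begin{proof}[Proof of Lemma \ref{linear}]
Lemma \ref{kernel}(i) with $j=0$, the $TT^*$ argument and the Littlewood-Paley inequality give $\|S(t)f\|_{L^4_{x,t}}\lesssim\|f\|_2$. Put $v_N=S(t)f_N$ and $c_N=\|\nabla f_N\|_2$. The time frequencies of $v_N$ are $O(N^3)$, so Bernstein's inequality in space-time gives
\[
\|v_N\|_{L^p_{x_1}L^q_{y,t}}\lesssim N^{\frac12-\frac1p-\frac5q}c_N,\qquad4\le p,q\le\infty.
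\]
Expand $(\sum v_N)^4$. Place the lowest frequency in $L^{16/3}_{x_1}L^\infty_{y,t}$, the highest in $L^{16/3}_{x_1}L^8_{y,t}$, and the other two in $Z$. Then
\begin{align*}
\|S(t)f\|_Z^4&\lesssim\sup_N\|v_N\|_Z^2\sum_{K\le N}\Big(\frac KN\Big)^{5/16}\jb{\log(N/K)}^2c_Kc_N\\
&\lesssim\|\nabla f\|_2^2\sup_N\|v_N\|_Z^2.
\end{align*}
Since $\|v_N\|_Z\le\|v_N\|^{3/4}_{L^4_{x_1}L^{12}_{y,t}}\|v_N\|_{L^\infty}^{1/4}$, we obtain \eqref{refined}. In particular, $\|S(t)f\|_{Y(\R)}\lesssim\|\nabla f\|_2$.

Next we recall the smoothing estimates of \cite{RV}, which extend those of \cite{KPV}:
\begin{gather*}
\|\nabla S(t)f\|_{L^\infty_{x_1}L^2_{y,t}}\lesssim\|f\|_2,\qquad\Big\|\nabla\int S(-s)F(s)\dd s\Big\|_2\lesssim\|F\|_{\N},\\
\Big\|\nabla^2\int_{-\infty}^tS(t-s)F(s)\dd s\Big\|_{L^\infty_{x_1}L^2_{y,t}}\lesssim\|F\|_{\N}.
\end{gather*}
They hold globally in time. The first is Plancherel's theorem in $(y,t)$ together with $\partial_{\xi_1}\omega\ge|\xi|^2$, and the second is its dual. The third reduces, by Plancherel's theorem, to a uniform bound for the residues in $\xi_1$ of $\xi_i\xi_j/(\omega-\tau)$. That bound follows from homogeneity, because $\xi_1^3+|\eta|^2\xi_1-\tau$ has simple roots for real $(\eta,\tau)\ne0$.

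It remains to bound the Duhamel term in $Y$. The estimates above do so without the restriction $s<t$. We restore the restriction by the Christ-Kiselev argument \cite{CK}, in the mixed norm form of \cite{MoR}. For disjoint intervals $I_j$, Minkowski's inequality gives
\[
\sum_j\|F\|_{\N(I_j)}^2\le\|F\|^2_{\N(\R)},\qquad\Big\|\sum_j\mathbf 1_{I_j}v_j\Big\|_{Y(\R)}^4\lesssim\sum_j\|v_j\|_{Y(I_j)}^4.
\]
Take the Whitney decomposition of $\{s<t\}$ with respect to the function $t\mapsto\|F\|^2_{\N((-\infty,t))}$. Its $k$-th generation contributes $O(2^{k/4-k/2}\|F\|_\N)$, and this is summable.
\end{proof}

\section{Well-posedness and conservation laws}\label{appB}

\begin{proof}[Proof of Proposition \ref{lwp}]
H\"older's inequality gives
\begin{equation}\label{multi}
\|v_1v_2v_3v_4\,\partial_1v_5\|_{\N(I)}\le\|\partial_1v_5\|_{L^4_{x,t}}\prod_{j=1}^4\|v_j\|_{Z(I)}.
\end{equation}
Hence $\|\partial_1(u^5-v^5)\|_\N\lesssim(\|u\|_Y+\|v\|_Y)^4\|u-v\|_Y$. By \eqref{lin}, the Duhamel map is a contraction on a small ball of $Y(I)$ whenever the free evolution is small in $Y(I)$. This is the case on short intervals, near $\pm\infty$, and on $\R$ for small data. We obtain (i) and the solutions with prescribed limit in (ii).

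If $u\in Y([0,T_+))$, then $\partial_1(u^5)\in\N([0,T_+))$. So $S(-t)u(t)$ converges in $\dot H^1$ as $t\to T_+$, and this forces $T_+=\infty$.

For disjoint intervals we have $\sum_j\|\tilde u\|_{Y(I_j)}^{16}\lesssim\|\tilde u\|_{Y(I)}^{16}$. Thus $I$ splits into $C(A)$ intervals on which $\|\tilde u\|_Y$ is small. On each of them, \eqref{lin}, the difference estimate and a continuity argument control $u-\tilde u$. This proves (iii). Part (iv) is (iii) with $\tilde u=S(t)u_0$, whose source is $O(\delta_1^4A)$ by \eqref{multi}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{flux}]
We work on a compact time interval. Since $\|u^5\|_{L^\infty_{x_1}L^2_{y,t}}\le\|\partial_1(u^5)\|_\N$, we have $w\in L^\infty_{x_1}L^2_{y,t}$. Put
\[
v=u_{\le K},\qquad\tilde w=w_{\le K},\qquad r=\mu\big(v^5-(u^5)_{\le K}\big).
\]
Then $\partial_tv=-\partial_1\tilde w$ and $\Delta v+\mu v^5=\tilde w+r$. For $\phi$ as in the statement, or for $\phi=1$,
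\[
\frac d{dt}\int e(v)\phi=-\frac12\int\tilde w^2\phi'-\int\partial_1(\phi'\partial_1v)\,\tilde w-\int\partial_1(\phi r)\,\tilde w.
\]
By \eqref{multi}, $\partial_1r\to0$ in $\N$ as $K\to\infty$, and hence $r\to0$ in $L^\infty_{x_1}L^2_{y,t}$. So the time integral of the last term tends to zero. The other terms converge by the $L^\infty_{x_1}L^2_{y,t}$ bounds and the decay of $\phi'$. The choice $\phi=1$ gives conservation of energy. Identity \eqref{eflux} follows from
\[
\int\partial_1(\phi'\partial_1u)\,w=\int\big(|\nabla\partial_1u|^2-5\mu u^4(\partial_1u)^2\big)\phi'-\frac12\int(\partial_1u)^2\phi'''.
\]

Finally, $u\in L^2_tH^2_{\rm loc}$ and $\partial_tu\in L^2_tH^{-1}_{\rm loc}$. For $\chi=\varphi(|x|/R)$ we may therefore compute
\[
\frac d{dt}\int u^2\chi=\int\Big(\tfrac{5\mu}3u^6-|\nabla u|^2\Big)\partial_1\chi-2\int\partial_1u\,\nabla u\cdot\nabla\chi+\int u^2\,\partial_1\Delta\chi.
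\]
Since $\int_{|x|\le2R}u^2\lesssim R^2\|u\|_6^2$, each term is $O(R^{-1})$. This proves \eqref{mflux}.
\end{proof}

\end{document}
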